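\documentclass[12pt]{amsart}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\numberwithin{equation}{section}

\begin{document}
\title[Singularities of $m$-subharmonic functions]
{Siu's Analyticity Theorem for $m$-Subharmonic Functions on Compact K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u$ be a quasi-$m$-subharmonic function on a compact K\"ahler manifold of dimension $n$, where $2\le m\le n$. We prove that the set where the logarithmic Lelong number of $u$ is at least $c>0$ is the union of an analytic set, whose components have codimension less than $m$, and a set of Hausdorff dimension at most $2(n-m)$. For $m<n$ this dimension bound is optimal. The result extends Siu's theorem to the potentials of complex Hessian equations, for which the usual $L^2$ construction of holomorphic functions is not available.

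The proof uses an $L^m$ estimate for the negative part of the complex Hessian, and extracts closed positive currents from Hessian products that are not themselves positive. As an application, a cohomology class containing a strictly $m$-positive current contains a smooth strictly $m$-positive form as soon as it has such a representative near finitely many subvarieties of codimension less than $m$, determined by the current.
\end{abstract}

\maketitle

\section{Introduction}

Plurisubharmonic functions are useful in complex geometry largely because their singularities are analytic. By Siu's theorem \cite{Siu74}, the set where the Lelong number is at least $c>0$ is an analytic subset. By Demailly's regularization theorem \cite{Dem92}, these subsets are the only obstruction to smoothing a K\"ahler current. These facts lead from weak solutions of Monge--Amp\`ere equations to subvarieties, for instance in the description of the K\"ahler cone by Demailly--P\u aun \cite{DP04}. Both are proved by constructing holomorphic functions with H\"ormander's $L^2$ estimate.

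For complex Hessian equations the admissible potentials are the $m$-subharmonic functions. Their potential theory was founded by B\l ocki \cite{Blo05} and developed in \cite{DK14,LN15,KN26}, among other works. Sun \cite{Sun26} recently built the parabolic theory for bounded potentials on domains, and proposed closed manifolds as a next step. The smooth existence theorems for Hessian equations and flows \cite{Sze18,PT21,CP22,Sun26} start from a smooth strictly $m$-positive form. To produce such a form from a weak one, one has to understand unbounded potentials.

The size of their singularities is now known: B\l ocki's integrability conjecture was proved in \cite{Opt26}, after partial results in \cite{DK14,Fang25}. Much less is known about where the singularities lie. The strongest ones, modelled on $-|z|^{2-2n/m}$, are studied in \cite{HL18,DK18,BG17}. Subvarieties of codimension less than $m$ appear at a different scale. Chu--McCleerey \cite{CM22} showed that, along a given submanifold of codimension less than $m$ in a compact K\"ahler manifold, an $m$-subharmonic function has at worst a logarithmic pole, and that the strength of the pole is constant. In their theorem the submanifold is part of the hypothesis. To our knowledge, it was not known for $m<n$ whether the poles of an $m$-subharmonic function force any subvariety to exist. We show that they do.

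Let $(X,\omega)$ be a connected K\"ahler manifold of dimension $n$, and let $2\le m\le n$. A function $u$ is \emph{quasi-$m$-subharmonic} if $\alpha+dd^cu$ is $m$-positive for some smooth real $(1,1)$-form $\alpha$; see Definition \ref{def:msh}. We define its Lelong number by the classical formula
\[
\nu(u,x):=\liminf_{r\to0}\frac{\sup_{B(x,r)}u}{\log r}\in[0,+\infty],
\qquad E_c(u):=\{x\in X:\nu(u,x)\ge c\}.
\]
Let $Z_c(u)$ be the union of all irreducible subvarieties of $X$ that are contained in $E_c(u)$ and have codimension less than $m$. Our main result is the following.

\begin{theorem}[Analyticity]\label{thm:main}
Let $u$ be a quasi-$m$-subharmonic function on a compact K\"ahler manifold $(X,\omega)$, and let $c>0$. Then $Z_c(u)$ is a closed analytic subset of $X$, and
\[
\dim_{\mathcal H}\bigl(E_c(u)\setminus Z_c(u)\bigr)\le 2(n-m).
\]
\end{theorem}

When $m<n$ the exceptional set cannot be removed, and the bound on its dimension is sharp. On a flat torus, $E_c(u)$ can be dense, and it can be an arbitrary closed subset of a subtorus of codimension $m$ (Proposition \ref{prop:examples}).

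The theorem has the following consequences. The first gives constancy of the Lelong number, as in \cite{CM22}, along possibly singular subvarieties.

\begin{corollary}\label{cor:generic}
Let $X$ and $u$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item Let $V$ be an irreducible subvariety of codimension less than $m$. Then $\inf_V\nu(u,\cdot)$ is finite. It is the value of $\nu(u,\cdot)$ at every point of $V$ outside countably many proper subvarieties and a set of Hausdorff dimension at most $2(n-m)$.
\item If $\{\nu(u,\cdot)>0\}$ has Hausdorff dimension greater than $2(n-m)$, then it contains a subvariety of $X$ of codimension less than $m$.
\end{enumerate}
\end{corollary}

For $m<n$, the quantity $\sup_{B(x,r)}u$ need not be convex in $\log r$, so even the finiteness of the Lelong number is in question. Our second result settles this with the same dimension bound. It does not require compactness.

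\begin{theorem}[Existence of Lelong numbers]\label{thm:local}
Let $u$ be quasi-$m$-subharmonic on a K\"ahler manifold. For all $x$ outside a set of Hausdorff dimension at most $2(n-m)$, the limit $\lim_{r\to0}(\log r)^{-1}\sup_{B(x,r)}u$ exists and is finite.
\end{theorem}

Finally, the sets $Z_c(u)$ carry the whole obstruction to smoothing. We write $\Gamma_m$ for the cone of strictly $m$-positive forms.

\begin{theorem}[Smoothing]\label{thm:smoothing}
For every compact K\"ahler manifold $(X,\omega)$ there is a constant $c_0>0$ with the following property. Let $\alpha$ be a smooth real $(1,1)$-form, and let $u$ be a quasi-$m$-subharmonic function such that $\alpha-\eps\omega+dd^cu$ is $m$-positive for some $\eps>0$. Suppose that $\alpha+dd^c\phi\in\Gamma_m$ on a neighborhood of $Z_{c_0\eps}(u)$, for some smooth function $\phi$ on that neighborhood. Then there is $v\in C^\infty(X)$ with $\alpha+dd^cv\in\Gamma_m$ on all of $X$.
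\end{theorem}

For example, suppose that $X$ has no proper subvariety of codimension less than $m$. Then every class containing a strictly $m$-positive current contains a smooth strictly $m$-positive form, and the existence theorems of \cite{Sze18,PT21} apply to it.

\vspace{2ex}

The proof of Theorem \ref{thm:main} begins with a local estimate. After regularizing a bounded $m$-subharmonic function at scale $R$, the negative part of its complex Hessian is bounded in $L^m$ by a power of $\log(1/R)$. We prove this by differentiating the smallest eigenvalue with respect to $R$. The argument uses the symmetry of third derivatives, as in the second order estimate of Hou--Ma--Wu \cite{HMW10}. Theorem \ref{thm:local} follows, together with a substitute for the upper semicontinuity of Lelong numbers.

We then argue by induction on the codimension $k<m$. We regularize $u$ at scale $e^{-t}$ by a sup-convolution, a tool used for Hessian equations by Cheng--Xu \cite{CX22}; see also \cite{Xu26}. This gives forms $A_t\in\Gamma_m$. We restrict $A_t^k$ to the region where the potential is below $-ct$. A cutoff argument of Skoda--El Mir type (cf.\ \cite{Sib85}) shows that the limit current is closed.

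The main point is that the limit is also positive, away from the subvarieties already found, although $A_t^k$ is not. By induction, the region has small projections to $\C^{n-k+1}$. Solving Monge--Amp\`ere equations on $\C^{n-k+1}$ then gives barriers that eliminate the negative part of $A_t^k$. They play the role that Oka's inequality plays in \cite{FS95}. We show that the slices of the limit have atoms on the set of large Lelong numbers. Siu's theorem for \emph{positive} currents, together with the bounded variation of slices (cf.\ \cite{AK00}), then produces the subvarieties. In codimension $m$, a mass estimate gives the dimension bound.

\section{Preliminaries and Definitions}

\subsection{$m$-positive forms}
We normalize $dd^c=\sqrt{-1}\partial\bar\partial$. The eigenvalues of a real $(1,1)$-form $A$ with respect to $\omega$ are $\lambda_1\ge\dots\ge\lambda_n$, and $\sigma_k(A)=\sigma_k(\lambda)$ is their $k$-th elementary symmetric function. Thus $\binom nkA^k\wedge\omega^{n-k}=\sigma_k(A)\omega^n$. We put $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. The tuples obtained by deleting entries of $\lambda$ are written $(\lambda|i)$ and $(\lambda|ij)$. We use the following standard facts \cite{Gar59,Blo05}.
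\begin{itemize}
\item The cone $\Gamma_k$ is open and convex, and $\overline\Gamma_k$ contains the nonnegative forms. If $A\in\Gamma_k$ and $B\in\overline\Gamma_k$, then $A+B\in\Gamma_k$ and $\sigma_k(A+B)\ge\sigma_k(A)$.
\item If $A_1,\dots,A_k\in\overline\Gamma_k$, then $A_1\wedge\dots\wedge A_k\wedge\omega^{n-k}\ge0$.
\item Restriction to a complex hyperplane maps $\Gamma_k$ into $\Gamma_{k-1}$. For $\lambda\in\Gamma_k$ we have $\lambda_k>0$ and
$0<\sigma_{k-1}(\lambda|1)\le\dots\le\sigma_{k-1}(\lambda|n)\le C\sigma_{k-1}(\lambda)$.
\item The function $\log\sigma_k$ is concave on $\Gamma_k$. If $A\in\Gamma_k$ and $B$ is any real $(1,1)$-form, the polynomial $s\mapsto\sigma_k(A+sB)$ has only real zeros.
\end{itemize}

A real $(1,1)$-current $T$ is \emph{$m$-positive} if $T\wedge A_1\wedge\dots\wedge A_{m-1}\wedge\omega^{n-m}\ge0$ for all smooth $A_i\in\Gamma_m$. Equivalently, $T$ has measure coefficients and its density with respect to its total variation lies in $\overline\Gamma_m$. Since $m\ge2$, we then have $|T|\le C\,T\wedge\omega^{n-1}$.

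\begin{definition}\label{def:msh}
Let $\alpha$ be a smooth real $(1,1)$-form. A function $u\not\equiv-\infty$ is \emph{$(\alpha,m)$-subharmonic} if it is locally the sum of a smooth function and a $\Delta_\omega$-subharmonic function, and $\alpha+dd^cu$ is $m$-positive. It is \emph{quasi-$m$-subharmonic} if this holds for some $\alpha$.
\end{definition}

In particular, in this paper $(\omega,m)$-subharmonic means that $\omega+dd^cu$ is $m$-positive. By \cite{HL13}, an upper semicontinuous function $u\not\equiv-\infty$ is $(\alpha,m)$-subharmonic if and only if $(\alpha+dd^c\varphi)(x)\in\overline\Gamma_m$ whenever a smooth function $\varphi$ touches $u$ from above at $x$.

We use Siu's theorem in the following form \cite{Siu74}, \cite[Chapter III, \S8]{Dem12}. Let $T$ be a closed positive current of bidimension $(q,q)$. Then the sets $\{\nu(T,\cdot)\ge c\}$, $c>0$, are analytic of dimension at most $q$. Moreover $T=\sum_i\gamma_i[V_i]+T_0$, where the $V_i$ are irreducible of dimension $q$, and $T_0$ is closed and positive with $\dim\{\nu(T_0,\cdot)\ge c\}<q$ for all $c>0$.

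\subsection{Two algebraic lemmas}
The form $A^k$ need not be positive when $A\in\Gamma_{k+1}$. It nevertheless satisfies the inequalities that we need.

\begin{lemma}\label{lem:CS}
Let $1\le k\le n-1$ and $A\in\Gamma_{k+1}$. There is $C=C(n)$ such that:
\begin{enumerate}
\item $|A^k|\le C\sigma_k(A)$;
\item $|df\wedge A^k|^2\,\omega^n\le C\sigma_k(A)\,df\wedge d^cf\wedge A^k\wedge\omega^{n-k-1}$ for every real function $f$;
\item the distance from $A^k$ to the cone of strongly positive forms is at most $C\bigl(\sigma_k(\lambda)\,\sigma_k(\lambda|k)\bigr)^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a real tuple $\mu$ and an index set $I$, put $\mu_I=\prod_{i\in I}\mu_i$. Comparing coefficients and using $\binom{2j}{j}-\binom{2j}{j-1}=\frac1{j+1}\binom{2j}{j}$, we find
\[
\sigma_k(\mu)^2-\sigma_{k-1}(\mu)\sigma_{k+1}(\mu)
=\int_0^1\sum_{|I|=|J|=k}s^{|I\setminus J|}\mu_I\mu_J\,ds .
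\]
The matrix $(s^{|I\setminus J|})$ is a principal submatrix of a tensor power of
$\left(\begin{smallmatrix}1&\sqrt s\\ \sqrt s&1\end{smallmatrix}\right)$. Its eigenvalues are therefore at least $(1-\sqrt s)^n$, and the right-hand side is at least $C^{-1}\sum_I\mu_I^2$.

Take $\mu=(\lambda|i)$. Then $\sigma_{k-1}(\mu)>0$ and $\sigma_{k+1}(\mu)+\lambda_i\sigma_k(\mu)=\sigma_{k+1}(\lambda)>0$. So the left-hand side is at most $\sigma_k(\mu)\bigl(\sigma_k(\mu)+\lambda_i\sigma_{k-1}(\mu)\bigr)=\sigma_k(\mu)\sigma_k(\lambda)$. Hence
\begin{equation}\label{eq:minor}
\lambda_I^2\le C\sigma_k(\lambda)\,\sigma_k(\lambda|i)\qquad\text{whenever } |I|=k \text{ and } i\notin I .
\end{equation}
In a frame that diagonalizes $A$, the coefficients of $A^k$ are $k!\lambda_I$. Every $I$ omits some index, which gives (1). Multiplying \eqref{eq:minor} by $|f_i|^2$ and summing gives (2). For (3), the term with $I=\{1,\dots,k\}$ is strongly positive, and every other $I$ omits some $i\le k$.
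\end{proof}

\begin{lemma}\label{lem:third}
Let $A=\operatorname{diag}(\lambda)\in\Gamma_m$ on $\C^n$, with $\lambda_n=-\Lambda<0$. Let $f$ be a smooth real function such that $A\pm\partial_\xi dd^cf(0)\in\overline\Gamma_m$ for every real unit vector $\xi$. Then
\[
\Lambda^{m-2}\,|\nabla f_{n\bar n}(0)|^2\le C\sigma_m(A).
\]
\end{lemma}

\begin{proof}
Put $B=\partial_\xi dd^cf(0)$. We have $\sigma_m(A+sB)=\sigma_m(A)\prod_{j=1}^m(1+s\mu_j)$ with $\mu_j\in[-1,1]$. So the first two derivatives of $\log\sigma_m(A+sB)$ at $s=0$ are at most $m$ in absolute value. By concavity, the diagonal entries of $B$ contribute a nonpositive amount to the second derivative. Therefore
\begin{equation}\label{eq:twoder}
\Bigl|\sum_i\sigma_{m-1}(\lambda|i)B_{i\bar i}\Bigr|\le m\sigma_m(A),\qquad
\sum_{i\ne j}\sigma_{m-2}(\lambda|ij)|B_{i\bar j}|^2\le m\sigma_m(A).
\end{equation}

Let $i\neq n$. For $1\le j\le m-1$ we have $0<\sigma_j(\lambda|i)=\sigma_j(\lambda|in)-\Lambda\sigma_{j-1}(\lambda|in)$. Thus $\sigma_{m-2}(\lambda|in)\ge\Lambda^{m-2}$. In the same way, $\sigma_{m-2}(\lambda|n)\ge\Lambda^{m-2}$ and $\sigma_m(\lambda|n)\ge\sigma_m(A)$.

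Set $\eta=(\sigma_m(A)/\Lambda^{m-2})^{1/2}$. The second inequality in \eqref{eq:twoder} gives $|\nabla f_{i\bar n}|\le C\eta$ for $i\ne n$. Since $f_{n\bar ni}=f_{i\bar nn}$ and $f_{i\bar in}=f_{n\bar ii}$, it follows that
\[
|f_{n\bar ni}|+|f_{i\bar in}|\le C\eta\qquad(i\ne n).
\]
In the first inequality of \eqref{eq:twoder}, the largest coefficient is $\sigma_{m-1}(\lambda|n)$. Hence $|f_{n\bar nn}|\le C\eta+C\sigma_m(A)/\sigma_{m-1}(\lambda|n)$. By Newton's inequality,
\[
\sigma_{m-1}(\lambda|n)^2\ge\sigma_m(\lambda|n)\,\sigma_{m-2}(\lambda|n)\ge\sigma_m(A)\Lambda^{m-2}.
\]
So $|f_{n\bar nn}|\le C\eta$ as well.
\end{proof}

\section{Lelong numbers outside a small set}

In this section we work on a \emph{standard ball}. By this we mean the closed ball $\overline B_4\subset\C^n$ with a smooth K\"ahler metric $\omega$ whose matrix is within $1/100$ of the identity in $C^{10}$. Every point of a K\"ahler manifold has arbitrarily small neighborhoods that become standard balls when the metric is multiplied by a large constant. On such a ball, a given quasi-$m$-subharmonic function is $(\omega,m)$-subharmonic once the constant is large enough.

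The radius $R$ always lies in $(0,R_0]$, with $R_0=R_0(n)$ small. By normal coordinates at $x$ we mean holomorphic coordinates, with uniform bounds, in which the metric is $I+O(|z|^2)$.

\subsection{Regularization}
Let $\chi(\zeta)$ be a multiple of $\exp(-1/(1-|\zeta|^2))$ on the unit ball, extended by zero and normalized to have integral one. For any kernel $\psi$ write $\psi_R=R^{-2n}\psi(\cdot/R)$. Let $S_Ru(x)$ be the mean of $u$ with respect to the probability measure proportional to $\chi(\dist(x,\cdot)/R)\,\omega^n$.

\begin{lemma}\label{lem:mollify}
Let $u$ be bounded and $(\alpha,m)$-subharmonic, let $x\in B_3$, and put $\delta_R=R+\osc_{B(x,4R)}u$. In normal coordinates at $x$ the following hold, with $C$ depending on $n$ and $\|\alpha\|_{C^1}$.
\begin{enumerate}
\item $|dd^cS_Ru(x)-dd^c(u*\chi_R)(0)|\le C\delta_R$.
\item There is a matrix-valued measure $\mu$, independent of $R$ and with values in the Euclidean cone $\overline\Gamma_m$, such that $\mu-\alpha(0)-dd^cu$ has mass at most $C\delta_RR^{2n}$ on $\{|z|\le R\}$.
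\item $\alpha+dd^cS_Ru+C\delta_R\,\omega\in\Gamma_m$ at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
After dilation by $1/R$, the metric and its derivatives differ from the Euclidean ones by $O(R^2)$. So the kernel of $S_R$ differs from $\chi(z-w)$ by $O(R^2)$ in $C^2$. Both kernels have integral one, so we may subtract a constant from $u$. Undoing the dilation gives (1).

Let $T=\alpha+dd^cu$. Integrating $T\wedge\omega^{n-1}$ against a cutoff function shows that $T$ has mass at most $C\delta_RR^{2n-2}$ on $\{|z|\le R\}$. If $g=I+O(|z|^2)$ is the matrix of $\omega$, then $\mu=g^{-1/2}Tg^{-1/2}$ satisfies (2). Since $\int\chi_R\,d\mu\in\overline\Gamma_m$, assertion (3) follows from (1) and (2).
\end{proof}

\subsection{The negative part of the complex Hessian}

\begin{proposition}\label{prop:negative}
Let $u$ be $(\omega,m)$-subharmonic on a standard ball, with $|u|\le1$. Let $\Lambda_R\ge0$ be the negative part of the smallest eigenvalue of $dd^cS_Ru$. Then
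\[
\int_{B_2}\Lambda_R^m\,\omega^n\le C(n)\log^6(1/R).
\]
\end{proposition}

\begin{proof}
Fix $x\in B_2$ and use normal coordinates at $x$. Put $A(R)=dd^c(u*\chi_R)(0)+C'I$. By Lemma \ref{lem:mollify} we can choose the constant $C'$ so that $A(R)\ge I+\int\chi_R\,d\mu$ for all $R$. For a larger constant $C''$ we have
\[
\sigma_m(A(R))\le F_R(x):=\sigma_m(dd^cS_Ru+C''\omega)(x).
\]
The form $dd^cS_Ru+C''\omega$ lies in $\Gamma_m$ on $B_3$, and $|S_Ru|\le1$. The Chern--Levine--Nirenberg inequality therefore gives $\int_{B_2}F_R\,\omega^n\le C$.

Let $x_1,\dots,x_{2n}$ be the real coordinates, and set $f^a=R\,u*(x_a\chi)_R$. Then
\begin{equation}\label{eq:scale}
R\,A'(R)=-\sum_a\partial_a\,dd^cf^a(0),\qquad
\partial_\xi dd^cf^a=dd^cu*\bigl(\partial_\xi(x_a\chi)\bigr)_R .
\end{equation}
Put $\ell=\log(1/R)$. On the unit ball we have $|\partial_\xi(x_a\chi)|\le C(\ell^2\chi+R^2)$. To see this, consider separately the points where $(1-|\zeta|^2)^{-1}\le3\ell$ and the remaining points. Now $\mu$ takes values in $\overline\Gamma_m$ and has mass $O(R^{2n-2})$ on $\{|z|\le R\}$. Using Lemma \ref{lem:mollify}(2), we obtain
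\[
C\ell^2A(R)\pm\partial_\xi dd^cf^a(0)\in\overline\Gamma_m\qquad(|\xi|=1).
\]

Let $\Lambda(R)$ be the negative part of the smallest eigenvalue of $A(R)$. It is locally Lipschitz in $R$. Where it is positive and differentiable, $\Lambda'(R)=-A'(R)_{n\bar n}$ in a unitary frame diagonalizing $A(R)$. Lemma \ref{lem:third} and \eqref{eq:scale} give
\[
\Bigl|R\frac{d}{dR}\Lambda(R)^{m/2}\Bigr|\le C\ell^2F_R(x)^{1/2}\qquad\text{for a.e. }R .
\]
We integrate from $R$ to $R_0$ and apply the Cauchy--Schwarz inequality:
\[
\Lambda(R)^m\le C+C\ell^5\int_R^{R_0}F_r(x)\,\frac{dr}r .
\]
Since $\Lambda_R(x)\le\Lambda(R)+C$, integration over $x$ finishes the proof.
\end{proof}

\subsection{Almost convexity of the means}
Let $u\le-1$ be $(\omega,m)$-subharmonic on a standard ball, with $\|u\|_{L^1}\le M$. For $x\in\overline B_1$ and integers $j\ge j_0(n)$, put
\[
a_j(x)=-S_{e^{-j}}u(x).
\]
These functions are continuous, and $1\le a_j\le CMe^{2nj}$. With $R=e^{-j}$, the weak Harnack inequality for $-u$ gives
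\begin{equation}\label{eq:harnack}
R^{-2n}\int_{B(x,10R)}|u|^{1+1/n}\,\omega^n\le Ca_j(x)^{1+1/n}.
\end{equation}
Let $0<\tau<1$ and $z\in B(x,\tau R)$. The mean value inequality, the Lipschitz bound for the kernel and \eqref{eq:harnack} give
\[
|u(z)|\ge(1-CR)|S_Ru(z)|\ge(1-CR-C\tau)\,a_j(x).
\]
On the other hand, $\sup_{B(x,R)}u\ge-a_j(x)$. So the lower and upper limits of $(\log r)^{-1}\sup_{B(x,r)}u$ agree with those of $a_j(x)/j$. In particular,
\begin{equation}\label{eq:nu}
\nu(u,x)=\liminf_{j\to\infty}a_j(x)/j .
\end{equation}

\begin{proposition}\label{prop:good}
Let $0<\eps<1/4$. There are sets $N_j\subset\overline B_1$, each covered by $Ce^{(2n-2m+3m\eps)j}$ balls of radius $e^{-j}$, with the following property. If $J>j_0$ and $x\in\overline B_1\setminus\bigcup_{j\ge J}N_j$, then $a_j(x)/j$ converges, and
\begin{equation}\label{eq:concave}
a_j(x)\le C_J\,j,\qquad a_i(x)\ge\frac ij\,a_j(x)-C_J\qquad(J\le i\le j).
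\end{equation}
The constant $C$ depends only on $n,M,\eps$, and $C_J$ depends only on $n,M,\eps,J$.
\end{proposition}

\begin{proof}
\textbf{Step 1: The sets $N_j$.}
Let $R=e^{-j}$. Consider the numbers $L=e^i$, $i\in\mathbb N$, with $L\le CMR^{-2n-1}$. There are at most $Cj$ of them. For each one, put
\[
u_L=\max(u/L,-1),\qquad w_L=S_{R^2}u_L .
\]
By Proposition \ref{prop:negative}, $dd^cw_L\ge-\Lambda^L\omega$ with $\Lambda^L\ge0$ and $\int_{B_2}(\Lambda^L)^m\omega^n\le Cj^6$. Let $N_j$ be the set of $x\in\overline B_1$ such that, for some $L$,
\[
R^{2-2n}\int_{B(x,10R)}\Lambda^L\,\omega^n>R^{2\eps}.
\]
At such a point, H\"older's inequality gives $\int_{B(x,10R)}(\Lambda^L)^m\omega^n\ge C^{-1}R^{2n-2m+2m\eps}$. So $N_j$ is covered by $Cj^7R^{2m-2n-2m\eps}$ balls of radius $R$, as required.

\medskip\noindent
\textbf{Step 2: Second differences.}
We claim that for $x\notin N_j$,
\begin{equation}\label{eq:second}
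a_{j+1}-2a_j+a_{j-1}\le\eps_ja_j,\qquad \eps_j:=Ce^{-\eps j/n}.
\end{equation}
Choose $L$ with $R^{-\eps}a_j\le L\le eR^{-\eps}a_j$. In normal coordinates at $x$, write $\bar h(s)=h*\chi_{e^{-s}}(0)$. For smooth $h$, the function $\tau\mapsto\int h(\tau\zeta)\chi(\zeta)\,d\zeta$ is radial in $\tau\in\C$. Computing its Laplacian gives
\[
\bar h''(s)=4e^{-2s}\int\sum_{k,l}h_{k\bar l}(e^{-s}\zeta)\,\zeta_k\bar\zeta_l\,\chi(\zeta)\,d\zeta .
\]
Since $x\notin N_j$, we get $\bar w_L''\ge-CR^{2\eps}$ on $[j-1,j+1]$. For $s\in\{j-1,j,j+1\}$ we also have
\[
|\bar w_L(s)-\bar u_L(s)|\le CR,\qquad
|L\bar u_L(s)-\bar u(s)|\le CL^{-1/n}a_j^{1+1/n},\qquad
|\bar u(s)+a_s|\le CR^2a_j .
\]
The first bound holds because $|u_L|\le1$ and $\chi$ is Lipschitz. The second follows from $0\le Lu_L-u\le L^{-1/n}|u|^{1+1/n}$ and \eqref{eq:harnack}. The third follows from the comparison of kernels in Lemma \ref{lem:mollify} and \eqref{eq:harnack}. Hence the left-hand side of \eqref{eq:second} is at most
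\[
C\bigl(LR^{2\eps}+LR+R^{\eps/n}a_j+R^2a_j\bigr)\le CR^{\eps/n}a_j .
\]

\medskip\noindent
\textbf{Step 3: Conclusion.}
Suppose that \eqref{eq:second} holds for all $j\ge J$. Let $b_j$ be the largest of the numbers $a_{J-1}$ and $a_i-a_{i-1}$, $J\le i\le j$. Then $a_j\le jb_j$ and $b_{j+1}\le(1+j\eps_j)b_j$. This proves $a_j\le C_Jj$.

The sequence $\tilde a_j=a_j-\sum_{i>j}(i-j)\eps_ia_i$ is therefore within $C_J$ of $a_j$, and it is concave by \eqref{eq:second}. So $a_j/j$ converges. For $J\le i<j$, concavity gives
\[
a_i\ge\frac{i-J}{j-J}\,a_j-C_J\ge\frac{i-J}{j}\,a_j-C_J .
\]
Together with $a_j\le C_Jj$, this is the second inequality in \eqref{eq:concave}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
The statement is local, so we may work on a standard ball and assume $u\le-1$. The set $\bigcap_J\bigcup_{j\ge J}N_j$ has Hausdorff dimension at most $2(n-m)+3m\eps$. Outside this set, $a_j/j$ has a finite limit. Now let $\eps\to0$.
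\end{proof}

\section{Sublevel sets and barriers}

From now on $X$ is compact, and $u\le-1$ is $(\alpha,m)$-subharmonic. We fix a number $H>0$, to be chosen in each application. Constants may depend on $X,\omega,\alpha,u$ and $H$. They do not depend on the parameter $t$, which is always a large integer.

\subsection{Sup-convolution}
Let $\varrho$ be a smooth function on $X\times X$ that equals $\dist^2$ near the diagonal and is positive off the diagonal. Define
\[
u^t(z)=\max_{w\in X}\Bigl[u(w)-\frac H2\log\bigl(1+e^{2t}\varrho(z,w)\bigr)\Bigr].
\]

\begin{lemma}\label{lem:supconv}
\begin{enumerate}
\item We have $-Ht-C\le u^t\le-1$ and $|\nabla u^t|\le Ce^t$. Moreover $u\le u^t(x)+H$ on $B(x,e^{-t})$.
\item If $0<c\le H$ and $u\le\frac c2\log\varrho(x,\cdot)+M$ on $X$, then $u^t(x)\le-ct+M$. Such an $M$ exists whenever $\nu(u,x)>c$.
\item Suppose that for every $z$ in an open set $O$, the maximum is attained at a point within distance $r$ of $z$. Then $u^t$ is $\bigl(\alpha+(C_0H+Cr)\omega,m\bigr)$-subharmonic on $O$, where $C_0$ depends only on $(X,\omega)$.
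\end{enumerate}
\end{lemma}

\begin{proof}
Assertions (1) and (2) follow from the definition and the bound $|\nabla\varrho|\le C\sqrt\varrho$.

For (3), let $\varphi$ touch $u^t$ from above at $z_0\in O$. Let $w_0$ be a maximum point with $r_0=\dist(z_0,w_0)\le r$. Choose a local biholomorphism $\Phi$ with $\Phi(z_0)=w_0$ whose differential at $z_0$ is an isometry. When $r_0$ is small, we take $\Phi$ affine in a coordinate chart, with $\Phi-\mathrm{id}=O(r_0)$ in $C^2$. Otherwise we only require uniform bounds on $\Phi$. Since $\varrho$ vanishes to second order on the diagonal, in both cases the function $f(z)=\varrho(z,\Phi(z))$ satisfies $dd^cf\le C_0f\omega$ at $z_0$. Thus, at $z_0$,
\[
dd^c\log(1+e^{2t}f)\le C_0\,\omega,\qquad \Phi^*\alpha\le\alpha+Cr\omega .
\]
The function $\varphi+\frac H2\log(1+e^{2t}f)$ touches $u\circ\Phi$ from above at $z_0$. It follows that $\alpha+(C_0H+Cr)\omega+dd^c\varphi\in\overline\Gamma_m$ at $z_0$.
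\end{proof}

Set $v_t=S_{e^{-t}}u^t$. Then $v_t\le-1$ is smooth and $|v_t-u^t|\le C$. By Lemmas \ref{lem:mollify} and \ref{lem:supconv}, there is a constant $C_1>0$ such that
\[
A_t:=C_1\omega+dd^cv_t\in\Gamma_m\quad\text{on }X.
\]
By Stokes' theorem,
\begin{equation}\label{eq:mass}
\int_XA_t^k\wedge\omega^{n-k}=C_1^k\int_X\omega^n\qquad(0\le k\le m).
\end{equation}
For $c>0$ we consider the compact sets
\[
D_t(c):=\{v_t\le-ct\}.
\]

\subsection{Sets with small projections}
A \emph{$q$-projection} is a map $p$ to $\C^q$, given by $q$ of the coordinates of a holomorphic chart and restricted to a compact subset of that chart. We write $p(E)$ for the image of the part of $E$ that lies in the domain of $p$, and $|\cdot|$ for Lebesgue outer measure.

\begin{definition}
A set $E\subset X$ is \emph{$q$-null} if $|p(E)|=0$ for every $q$-projection $p$.
\end{definition}

A set of zero $\mathcal H^{2q}$ measure is $q$-null. A nonempty open subset of an irreducible subvariety of dimension at least $q$ is not.

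\begin{proposition}\label{prop:barrier}
Let $1\le k\le m$ and $q=n-k+1$. Let $K\subset X$ be compact, and suppose that $E_c(u)\cap K$ is $q$-null.
\begin{enumerate}
\item There are $b_t\in C^\infty(X)$ and $\eta_t\to0$ such that $|b_t|\le\eta_t$, the form $P_t=\eta_t\omega+dd^cb_t$ is nonnegative on $X$, and $P_t$ has at least $k$ eigenvalues $\ge1$ at each point of $D_t(c)\cap K$.
\item Given $\xi\in C^\infty(X)$ and $Q>0$, there are smooth functions $\xi_t$ converging uniformly to $\xi$ such that $dd^c\xi_t-Q\omega\in\Gamma_k$ on $D_t(c)\cap K$ for large $t$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: The projections of $D_t(c)\cap K$ become small.}
Let $p$ be a $q$-projection. We show that $|p(D_t(c)\cap K)|\to0$. By a finite covering, we may assume that $K$ lies in the domain of $p$ and in the part $\overline B_1$ of a standard ball.

Apply Proposition \ref{prop:good} with $3m\eps=1$. Since $2q\ge2n-2m+2$, the set $N^J=\bigcup_{j\ge J}N_j$ satisfies $|p(N^J)|\le Ce^{-J}$. If $x\in D_t(c)\cap K$, then $a_t(x)\ge ct-C$ by Lemma \ref{lem:supconv}(1). By \eqref{eq:concave}, the set $D_t(c)\cap K\setminus N^J$ is contained in
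\[
F_t=\{x\in K: a_i(x)\ge ci-C'_J\ \text{ for }J\le i\le t\}.
\]
The sets $F_t$ are compact and decrease with $t$. By \eqref{eq:nu}, their intersection lies in $E_c(u)\cap K$. Hence $|p(F_t)|\to0$. Letting $J\to\infty$ proves the claim.

\medskip\noindent
\textbf{Step 2: Local barriers.}
Let $B'\Subset B$ be concentric balls, relatively compact in a chart. Let $p$ run over the $\binom nq$ coordinate projections. For each $p$, choose smooth positive functions $f_t$ on a large closed ball in $\C^q$, such that $f_t\ge1$ on $p(D_t(c)\cap K\cap\overline{B'})$ and $\|f_t\|_{L^2}\to0$.

Let $\psi_{p,t}$ be the smooth plurisubharmonic solution of $\det(\psi_{i\bar j})=f_t$ with zero boundary values \cite{CKNS85}. Then $\|\psi_{p,t}\|_\infty\le C\|f_t\|_{L^2}^{1/q}\to0$ by \cite{Kol98}. The function $\beta_t=\sum_p\psi_{p,t}\circ p$ is plurisubharmonic on $B$, and $-\eps_t\le\beta_t\le0$ for some positive numbers $\eps_t\to0$.

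By the Cauchy--Binet formula, on every $q$-dimensional subspace $V\subset\C^n$ some $p$ restricts to an isomorphism whose inverse has norm at most $C(n)$. Also, the complex Hessian of $\psi_{p,t}$ has trace at least $1$ wherever $f_t\ge1$. So at points of $D_t(c)\cap K\cap\overline{B'}$, the trace of $dd^c\beta_t$ on every such $V$ is at least $1/C$. Take $V$ spanned by eigenvectors for the $q$ smallest eigenvalues. We conclude that $\lambda_k(dd^c\beta_t)\ge1/C$ at these points.

\medskip\noindent
\textbf{Step 3: Gluing.}
Choose $\theta\in C_c^\infty(B)$ equal to $1$ near $\overline{B'}$. Let $h_t$ be smooth and convex, with $0\le h_t'\le1$, constant on $(-\infty,0]$, and equal to the identity on $[2\eps_t,\infty)$. The function $h_t(\beta_t+4\eps_t\theta)$ extends to $X$ by a constant. It is $O(\eps_t)$, its complex Hessian is at least $-C\eps_t\omega$, and it equals $\beta_t+4\eps_t$ near $\overline{B'}$. Sum these functions over finitely many balls $B'$ covering $X$, and multiply by a constant. This proves (1).

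Since $(1,\dots,1,0,\dots,0)$, with $k$ entries equal to one, lies in the open cone $\Gamma_k$, there is $\kappa>0$ such that $P_t-\kappa\omega\in\Gamma_k$ on $D_t(c)\cap K$. For (2), take $\xi_t=\xi+Q'b_t$ with a large constant $Q'$.
\end{proof}

\subsection{Hessian measures of lower order}

\begin{lemma}\label{lem:lower}
Let $1\le k\le m$. Let $W\subset X$ be open, and suppose that $E_c(u)\cap W$ is $(n-k+1)$-null. Then for every compact $K\subset W$ and every $c_1>c$,
\[
t^j\int_{D_t(c_1)\cap K}\sigma_{k-j}(A_t)\,\omega^n\longrightarrow0\qquad(1\le j\le k).
\]
\end{lemma}

\begin{proof}
Let $K'\subset W$ be a compact neighborhood of $K$. Choose a smooth function $\xi\le-(c+c_1)/2$, with equality on $K$ and with $\xi\le-H-1$ outside $K'$. Given $Q$, let $\xi_t$ be provided by Proposition \ref{prop:barrier}(2) for $K'$. Put $f=v_t-t\xi_t$ and $O=\{f<0\}$. For large $t$,
\[
D_t(c_1)\cap K\subset O\subset D_t(c)\cap K' .
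\]
So the form $B=C_1\omega+t\,dd^c\xi_t$ satisfies $B-tQ\omega\in\Gamma_k$ on $O$.

Write $(A_t^k-B^j\wedge A_t^{k-j})\wedge\omega^{n-k}=dd^cf\wedge\Psi$. The form $\Psi$ is a sum of terms $A_t^i\wedge B^{k-1-i}\wedge\omega^{n-k}$, so it is closed, and positive on $O$. If $h$ is smooth, nonincreasing and zero on $[0,\infty)$, then
\[
\int_Xh(f)\,dd^cf\wedge\Psi=-\int_Xh'(f)\,df\wedge d^cf\wedge\Psi\ge0 .
\]
Let $h$ increase to the indicator function of $(-\infty,0)$. With \eqref{eq:mass} we obtain
\[
(tQ)^j\int_OA_t^{k-j}\wedge\omega^{n-k+j}
\le\int_OB^j\wedge A_t^{k-j}\wedge\omega^{n-k}
\le\int_OA_t^k\wedge\omega^{n-k}\le C .
\]
Since $Q$ is arbitrary, the lemma follows.
\end{proof}

\section{Construction of the subvarieties}

\subsection{Two preliminary results}

\begin{lemma}\label{lem:well}
Let $w$ be a smooth function on $\overline B_r\subset\C^k$. Suppose that $w\ge0$ on $\partial B_r$, and that $w\le-M<0$ on $B_\rho$ for some $0<\rho<r$. Then
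\[
\int_{\{w<0\}}\bigl((dd^cw)^k\bigr)_+\ge\Bigl(\frac{\pi M}{\log(r/\rho)}\Bigr)^k .
\]
\end{lemma}

\begin{proof}
Let $0<\eps<M$. Choose a smooth volume form $\Omega$ on $\overline B_r$ such that $\Omega>(dd^cw)^k$ on $\{w\le-\eps\}$, and such that $\int\Omega$ exceeds the left-hand side by at most $\eps$. Let $\varphi$ be the smooth plurisubharmonic solution of $(dd^c\varphi)^k=\Omega$ with zero boundary values.

We claim that $\varphi\le w+\eps$. Otherwise, at a maximum point of $\varphi-w$ we would have $w<-\eps$ and $dd^cw\ge dd^c\varphi>0$, contrary to the choice of $\Omega$. By the maximum principle on $B_r\setminus B_\rho$, it follows that
\[
\varphi\le(M-\eps)\max\Bigl(\frac{\log(|z|/r)}{\log(r/\rho)},-1\Bigr).
\]
The comparison principle gives $\int\Omega\ge\bigl(\pi(M-\eps)/\log(r/\rho)\bigr)^k$. Let $\eps\to0$.
\end{proof}

The next lemma is a form of the constancy theorem of \cite{CM22}. We give a proof that allows singular subvarieties.

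\begin{lemma}\label{lem:constancy}
Let $V\subset X$ be an irreducible subvariety of dimension $q>n-m$. If $\mathcal H^{2q}(V\cap E_c(u))>0$, then $V\subset E_c(u)$.
\end{lemma}

\begin{proof}
Take $H>c$, and put $f_t=v_t/t$. These functions are negative and uniformly bounded. Since $V$ has codimension less than $m$, the restriction of $A_t$ to $V_{\rm reg}$ has positive trace. Hence $\Delta_Vf_t\ge-C/t$, and Stokes' theorem gives
\[
\int_Vdf_t\wedge d^cf_t\wedge\omega^{q-1}\le\frac1t\int_V(-f_t)\,A_t\wedge\omega^{q-1}\le\frac Ct .
\]
By Lemma \ref{lem:supconv}(2), $\limsup f_t\le-c$ on $E_c(u)$. The manifold $V_{\rm reg}$ is connected and has finite volume. The Poincar\'e inequality on an exhaustion of $V_{\rm reg}$ by smooth domains therefore shows that $(f_t+c)_+\to0$ in $L^1(V)$.

A subvariety of a K\"ahler manifold is a stationary varifold. So the mean value inequality of \cite{MS73} applies to the function $h=(f_t+c)_++C/t$, which satisfies $\Delta_Vh\ge-h$. It gives $\sup_V(f_t+c)_+\to0$. By Lemma \ref{lem:supconv}(1), $\sup_{B(x,e^{-t})}u\le-ct+o(t)$ for every $x\in V$.
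\end{proof}

\subsection{The inductive step}

\begin{proposition}\label{prop:step}
Let $1\le k\le m-1$ and $q=n-k$. Let $Y\subsetneq X$ be a closed analytic subset, and suppose that $E_c(u)\setminus Y$ is $(q+1)$-null. Then for every $c'>c$ there is a finite union $Z$ of irreducible $q$-dimensional subvarieties of $X$ such that $E_{c'}(u)\setminus(Y\cup Z)$ is $q$-null.
\end{proposition}

\begin{proof}
Put $W=X\setminus Y$, and fix $c<c_1<c_2<c'<H$. Let $\theta:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,-c_1]$ and to $0$ on $[-c,\infty)$. Define
\[
T_t=\theta(v_t/t)\,A_t^k .
\]
By Lemma \ref{lem:CS}(1) and \eqref{eq:mass}, these forms are bounded in $L^1$. We pass to a subsequence along which $T_t$ converges weakly to a current $T$.

\medskip\noindent
\textbf{Step 1: $T$ is closed.}
Since $k+1\le m$ and $-Ct\le v_t\le0$,
\[
\int_Xdv_t\wedge d^cv_t\wedge A_t^k\wedge\omega^{n-k-1}
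\le\int_X(-v_t)\,A_t^{k+1}\wedge\omega^{n-k-1}\le Ct .
\]
Lemma \ref{lem:CS}(2) and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:closed}
\|dT_t\|_{L^1}\le\frac Ct\,\|dv_t\wedge A_t^k\|_{L^1}\le Ct^{-1/2}.
\end{equation}

\medskip\noindent
\textbf{Step 2: $T$ is positive on $W$.}
Let $K\subset W$ be compact, and let $P_t$ be given by Proposition \ref{prop:barrier}(1). Let $\lambda$ be the eigenvalues of $A_t$. In a frame diagonalizing $A_t$, the density of $P_t\wedge A_t^k\wedge\omega^{n-k-1}$ is a constant multiple of $\sum_i\sigma_k(\lambda|i)(P_t)_{i\bar i}$. All terms of this sum are nonnegative. On $D_t(c)\cap K$ we have $\sum_{i\ge k}(P_t)_{i\bar i}\ge1$, so the sum is at least $\sigma_k(\lambda|k)$ there. By Stokes' theorem,
\[
\int_{D_t(c)\cap K}\sigma_k(\lambda|k)\,\omega^n
\le C\int_XP_t\wedge A_t^k\wedge\omega^{n-k-1}\le C\eta_t .
\]
Let $n_t$ be the pointwise distance from $T_t$ to the cone of strongly positive forms. Lemma \ref{lem:CS}(3) gives
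\begin{equation}\label{eq:positive}
\int_Kn_t\,\omega^n\le C\eta_t^{1/2}\longrightarrow0 .
\end{equation}
So $T$ is a closed positive current of bidimension $(q,q)$ on $W$.

\medskip\noindent
\textbf{Step 3: The slices of $T$ have atoms on $E_{c'}(u)$.}
Take a chart in $W$ with coordinates $(z,y)\in\C^k\times\C^q$, and let $p(z,y)=y$. Let $0\le\phi\le1$ be a test function in this chart, and let $U$ be the interior of $\{\phi=1\}$.

We have $d\,p_*(\phi T_t)=p_*(d\phi\wedge T_t+\phi\,dT_t)$. By \eqref{eq:closed}, the functions $p_*(\phi T_t)$ are therefore bounded in $BV(\C^q)$, and they converge to $p_*(\phi T)$ in $L^1$. We claim that
\begin{equation}\label{eq:atom}
p_*(\phi T)(y)\ge\gamma:=\bigl(\pi(c_2-c_1)\bigr)^k
\qquad\text{for a.e. }y\in p(E_{c'}(u)\cap U).
\end{equation}

Consider the error
\[
e_t(y)=\int_{p^{-1}(y)\cap\operatorname{supp}\phi}
\Bigl(n_t+\mathbf 1_{D_t(c_1)}\sum_{j=1}^kt^j\sigma_{k-j}(A_t)\Bigr)\,dV(z).
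\]
It tends to $0$ in $L^1(\C^q)$, by \eqref{eq:positive} and Lemma \ref{lem:lower}. Along a further subsequence, almost every $y$ satisfies $e_t(y)\to0$ and $p_*(\phi T_t)(y)\to p_*(\phi T)(y)$. Fix such a $y$, and suppose that $(z_0,y)\in E_{c'}(u)\cap U$. Choose $r$ with $\overline B(z_0,r)\times\{y\}\subset U$, and put
\[
w(z)=v_t(z,y)+c_1t+Ht\,|z-z_0|^2/r^2 .
\]
For large $t$, Lemma \ref{lem:supconv} shows that $w\ge0$ on $\partial B(z_0,r)$ and $w\le-(c_2-c_1)t$ on $B(z_0,e^{-t})$. The set $\{w<0\}$ lies in $D_t(c_1)$, where $T_t=A_t^k$. Moreover $dd^cw$ differs by $O(t)$ from the restriction of $A_t$ to the slice. We expand $(dd^cw)^k$ and apply Lemma \ref{lem:CS}(1) to the lower powers of $A_t$. With Lemma \ref{lem:well}, this gives
\[
\gamma-o(1)\le\int_{\{w<0\}}\bigl((dd^cw)^k\bigr)_+\le p_*(\phi T_t)(y)+C_r\,e_t(y).
\]
Letting $t\to\infty$ proves \eqref{eq:atom}.

\medskip\noindent
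\textbf{Step 4: From atoms to subvarieties.}
Let $T=\sum_i\gamma_i[V_i]+T_0$ be the Siu decomposition on $W$. The union of the $V_i$ with $\gamma_i\ge\gamma/2$ is analytic in $W$ and has finite volume. By Bishop's theorem \cite{Bis64}, its closure $Z$ is an analytic subset of $X$, either empty or of pure dimension $q$.

Take a chart $\Delta\Subset X\setminus(Y\cup Z)$ whose coordinates are defined near $\overline\Delta$, a projection $p$ as in Step 3, and a compact set $K_0\subset\Delta$. We must show that $|p(E_{c'}(u)\cap K_0)|=0$.

Let $\eps>0$. Write $T=T'+T''$ on $\Delta$, where $T'$ is the finite sum of the terms $\gamma_i[V_i]$ with $\gamma_i\ge\eps$ that meet $\Delta$. The set $\Sigma=\{\nu(T'',\cdot)\ge\eps\}$ is analytic of dimension less than $q$, so $|p(\Sigma)|=0$. It suffices to prove that
\begin{equation}\label{eq:goal}
|p(E_{c'}(u)\cap K)|\le C\eps^{1/(2q-1)}
\end{equation}
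for every compact $K\subset K_0\setminus\Sigma$, with $C$ independent of $K$ and $\eps$.

For small $r$, cover $K$ by balls $B(x_a,r/2)$ centered on $K$, such that the balls $B(x_a,r)$ have bounded overlap. Let $\phi_a$ be a cutoff function supported in $B(x_a,r)$, equal to $1$ on $B(x_a,r/2)$, with $|d\phi_a|\le C/r$. By \eqref{eq:atom}, almost every $y\in p(E_{c'}(u)\cap K)$ satisfies, for some $a$,
\[
p_*(\phi_aT')(y)\ge\gamma/2\qquad\text{or}\qquad p_*(\phi_aT'')(y)\ge\gamma/2 .
\]
For almost every $y$, the slice of $T'$ in $\Delta$ consists of finitely many distinct points, each of mass less than $\gamma/2$. So the measure of the set where the first alternative holds tends to $0$ with $r$.

For the second alternative, let $\mu_a$ be the mass of $T''$ on $B(x_a,r)$. By Lelong's monotonicity formula and the compactness of $K$, we have $\mu_a\le C\eps r^{2q}$ for all $a$ once $r$ is small. The function $p_*(\phi_aT'')$ has compact support. Since $T''$ is closed, its total variation is at most $C\mu_a/r$. The Sobolev inequality in $\mathbb R^{2q}$ gives
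\[
\bigl|\{p_*(\phi_aT'')\ge\gamma/2\}\bigr|\le C(\mu_a/r)^{2q/(2q-1)}\le C\eps^{1/(2q-1)}\mu_a .
\]
Finally, $\sum_a\mu_a$ is bounded by a multiple of the mass of $T$. Summing over $a$ and letting $r\to0$ proves \eqref{eq:goal}.
\end{proof}

\section{The dimension of the exceptional set}

\begin{proposition}\label{prop:dimension}
Let $W\subset X$ be open, and suppose that $E_c(u)\cap W$ is $(n-m+1)$-null. Then $\dim_{\mathcal H}(E_{c'}(u)\cap W)\le2(n-m)$ for every $c'>c$.
\end{proposition}

\begin{proof}
Fix $c<c_1<c_2<c'<H$, and suppose that $\mathcal H^s(E_{c'}(u)\cap W)>0$ for some $s>2(n-m)$. The sets $\{x:u\le\frac{c_2}2\log\varrho(x,\cdot)+M\text{ on }X\}$, $M\in\mathbb N$, are closed and cover $E_{c'}(u)$. By Lemma \ref{lem:supconv}, there is a compact set $K\subset W$ with $\mathcal H^s(K)>0$ such that
\begin{equation}\label{eq:deep}
v_t\le-c_2t+C\quad\text{on the }e^{-t}\text{-neighborhood of }K.
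\end{equation}

Let $\mathcal H^s_\infty$ denote Hausdorff content. Call a ball $B(x,r)$ \emph{dense} if $\mathcal H^s_\infty(K\cap B(x,r))\ge\kappa r^s$. By \cite[2.10.19(2)]{Fed69}, we can choose $\kappa=\kappa(s)>0$ so that $\mathcal H^s$-almost every point of $K$ is the center of arbitrarily small dense balls. We claim that there is $\gamma>0$ such that every sufficiently small dense ball satisfies
\begin{equation}\label{eq:ballmass}
\liminf_{t\to\infty}\int_{B(x,10r)}A_t^m\wedge\omega^{n-m}\ge\gamma\,r^{2(n-m)}.
\end{equation}

\medskip\noindent
\textbf{Step 1: An auxiliary Dirichlet problem.}
Dilate normal coordinates at $x$ by $1/(2r)$, and put $\tilde\omega=(2r)^{-2}\omega$. This gives a standard ball with $B(x,r)\subset B_1$ and $\overline B_4\subset B(x,10r)\subset W$. By \cite{CP22}, there is a smooth function $\varphi\le0$ on $\overline B_4$, with $dd^c\varphi\in\Gamma_m$, such that
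\[
(dd^c\varphi)^m\wedge\tilde\omega^{n-m}=2A_t^m\wedge\tilde\omega^{n-m}\ \text{ in }B_4,\qquad
\varphi=0\ \text{ on }\partial B_4 .
\]
Indeed, a large multiple of $\psi=|z|^2-16$ is a subsolution. Let $\mu_t$ be the integral of the right-hand side over $B_4$. Integrating by parts $m$ times, as in \cite{Blo93}, gives
\[
\int_{B_4}(-\varphi)^m(dd^c\psi)^m\wedge\tilde\omega^{n-m}\le m!\,\|\psi\|_\infty^m\,\mu_t .
\]
So the function $\tilde\varphi=\mu_t^{-1/m}\varphi-1$ satisfies $\|\tilde\varphi\|_{L^1(B_4)}\le C(n)$.

\medskip\noindent
\textbf{Step 2: Comparison.}
Choose a smooth function $\xi\le-c_1$ on $X$, with $\xi=-c_1$ on $B_2$ and $\xi=-H-1$ outside $B_3$. Proposition \ref{prop:barrier}(2), with $k=m$, gives $\xi_t\to\xi$ such that $dd^c\xi_t\in\Gamma_m$ on $D_t(c)\cap\overline B_3$. For large $t$, the function $g=v_t-t\xi_t$ is negative only at points of $D_t(c)\cap B_3$.

We claim that $\varphi\le g$. At a positive maximum of $\varphi-g$ we would have $g<0$, and therefore
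\[
A_t\ge dd^c\varphi+t\,dd^c\xi_t\quad\text{with}\quad dd^c\xi_t\in\Gamma_m .
\]
This gives $\sigma_m(A_t)\ge\sigma_m(dd^c\varphi)=2\sigma_m(A_t)$, which is impossible. By \eqref{eq:deep}, for large $t$ we thus have
\begin{equation}\label{eq:phideep}
\varphi\le-\tfrac12(c_2-c_1)\,t\quad\text{on the }e^{-t}\text{-neighborhood of }K\cap B_1,
\end{equation}
where distances are measured with $\tilde\omega$.

\medskip\noindent
\textbf{Step 3: Proof of \eqref{eq:ballmass}.}
Apply Proposition \ref{prop:good} to $\tilde\varphi$, with $\eps$ so small that $2(n-m)+3m\eps<s$. Then $\mathcal H^s_\infty(\bigcup_{j\ge J}N_j)\to0$ as $J\to\infty$, uniformly in $t$ and in the ball. Since the ball is dense, the content of $K\cap B_1$ in the dilated metric is at least $2^{-s}\kappa$. So for some $J=J(n,m,s)$, there is a point of $K\cap B_1$ outside $\bigcup_{j\ge J}N_j$. At this point, \eqref{eq:phideep} and the first inequality in \eqref{eq:concave}, with $j=t$, give
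\[
\tfrac12(c_2-c_1)\,t\,\mu_t^{-1/m}\le C_J\,t .
\]
Hence $\mu_t$ is bounded below, for large $t$, by a positive constant that does not depend on the ball. Since $\tilde\omega^{n-m}=(2r)^{-2(n-m)}\omega^{n-m}$, this proves \eqref{eq:ballmass}.

\medskip\noindent
\textbf{Step 4: Conclusion.}
Fix a small $r_0>0$. By the Vitali covering lemma, there are dense balls $B(x_i,r_i)$ with $r_i\le r_0$, such that the balls $B(x_i,10r_i)$ are disjoint and the balls $B(x_i,50r_i)$ cover $\mathcal H^s$-almost all of $K$. Then $\sum_ir_i^s\ge C^{-1}\mathcal H^s_\infty(K)>0$. By \eqref{eq:mass} and \eqref{eq:ballmass},
\[
C_1^m\int_X\omega^n\ge\gamma\sum_ir_i^{2(n-m)}\ge C^{-1}\gamma\,r_0^{2(n-m)-s}\,\mathcal H^s_\infty(K).
\]
Letting $r_0\to0$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $0\le k\le m-1$, let $Z^k(c)$ be the union of the irreducible subvarieties of codimension at most $k$ that are contained in $E_c(u)$. We prove the following statement by induction on $k$:
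\begin{center}
for every $c>0$, the set $Z^k(c)$ is analytic and $E_c(u)\setminus Z^k(c)$ is $(n-k)$-null.
\end{center}
For $k=0$ it holds because $E_c(u)\subset\{u=-\infty\}$ has measure zero.

Suppose that the statement holds for $k-1$, and let $c'>0$. As $c$ increases to $c'$, the analytic sets $Z^{k-1}(c)$ decrease, so they are eventually constant. The constant value lies in $\bigcap_{c<c'}E_c(u)=E_{c'}(u)$. Hence
\begin{equation}\label{eq:stable}
Z^{k-1}(c)=Z^{k-1}(c')\quad\text{for some }c<c'.
\end{equation}
Apply Proposition \ref{prop:step} with $Y=Z^{k-1}(c')$ and $q=n-k$. We may discard the components of $Z$ that meet $E_{c'}(u)$ in a set of zero $\mathcal H^{2q}$ measure. By Lemma \ref{lem:constancy}, the other components lie in $E_{c'}(u)$. So $Y\cup Z\subset Z^k(c')$, and $E_{c'}(u)\setminus(Y\cup Z)$ is $q$-null. The latter property forces every irreducible subvariety of dimension at least $q$ in $E_{c'}(u)$ to lie in $Y\cup Z$. Thus $Z^k(c')=Y\cup Z$, and the induction is complete.

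In particular, $Z_{c'}(u)=Z^{m-1}(c')$ is analytic, and \eqref{eq:stable} also holds for $k=m$. Proposition \ref{prop:dimension}, applied to $W=X\setminus Z_{c'}(u)$, gives the dimension bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:generic}]
The number $c_V=\inf_V\nu(u,\cdot)$ is finite by Theorem \ref{thm:local}. If $c>c_V$, then $V\cap Z_c(u)$ is a proper subvariety of $V$. Applying Theorem \ref{thm:main} to all rational $c>c_V$ gives (1). Applying it to $c=1/j$, $j\ge1$, gives (2).
\end{proof}

\section{Smoothing of $m$-positive currents}

The gluing below follows the pattern of \cite{DP04}. The barriers of Proposition \ref{prop:barrier} take the place of a regularization with analytic singularities.

\begin{proof}[Proof of Theorem \ref{thm:smoothing}]
We may assume $u\le-1$. Let $C_0$ be the constant in Lemma \ref{lem:supconv}(3). Put $c_0=1/(8C_0)$, $c=c_0\eps$ and $H=2c$.

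Consider the open set $O_t=\{u^t>-1.9\,ct\}$. If $z\in O_t$, every maximum point $w$ in the definition of $u^t(z)$ satisfies $\varrho(z,w)\le e^{-t/10}$. Apply Lemma \ref{lem:supconv}(3) to the form $\alpha-\eps\omega$. It shows that $u^t$ is $(\alpha-\frac\eps2\omega,m)$-subharmonic on $O_t$ for large $t$.

Choose open neighborhoods $U''\Subset U'\Subset U$ of $Z_c(u)$ such that $\alpha+dd^c\phi\in\Gamma_m$ near $\overline U$. We take them empty if $Z_c(u)$ is empty. Choose a smooth function $\xi\le-1.2\,c$, with equality outside $U'$ and with $\xi=-3c$ on $U''$. By Theorem \ref{thm:main}, the set $E_c(u)\setminus U''$ is $(n-m+1)$-null. Proposition \ref{prop:barrier}(2) gives $\xi_t\to\xi$ such that $dd^c\xi_t-\omega\in\Gamma_m$ on $D_t(c)\setminus U''$. For a large $t$, define
\[
f=\begin{cases}
\max\{u^t,\ t\xi_t,\ \phi-1.5\,ct\}&\text{on }U,\\
\max\{u^t,\ t\xi_t\}&\text{on }X\setminus U.
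\end{cases}
\]
Near $\partial U$ we have $t\xi_t>\phi-1.5\,ct$, so $f$ is continuous. Moreover $f\ge-1.6\,ct$ on $X$.

A point where $f=u^t$ therefore lies in $O_t$. At a point where $f=t\xi_t$, we have $-2ct-C\le u^t\le t\xi_t$. Such a point lies in $D_t(c)\setminus U''$, where $\alpha-\omega+t\,dd^c\xi_t\in\Gamma_m$. At all remaining points $f=\phi-1.5\,ct$.

A test function that touches $f$ from above also touches any of the functions that attains the maximum there. Hence $f$ is $(\alpha-\eps'\omega,m)$-subharmonic on $X$ for some $\eps'>0$. Since $f$ is uniformly continuous, Lemma \ref{lem:mollify}(3) shows that $v=S_Rf$ has the required property for small $R$.
\end{proof}

\section{Sharpness}

Poles of variable strength along submanifolds are studied in \cite{CM22}. The following explicit examples suffice for our purpose.

\begin{proposition}\label{prop:examples}
Let $2\le m<n$, and let $X=\C^n/(\mathbb Z+\sqrt{-1}\,\mathbb Z)^n$ with the standard flat metric. Write $z=(z',z'')\in\C^m\times\C^{n-m}$, and let $Y=\{z'=0\}\subset X$.
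\begin{enumerate}
\item Every closed subset of $Y$ equals $E_2(u)$ for some quasi-$m$-subharmonic function $u$.
\item There is a quasi-$m$-subharmonic function with $\nu(u,\cdot)=+\infty$ on a dense set.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Choose a smooth function $\theta:Y\to[\frac12,1]$ that equals $1$ exactly on the given closed set. Put $r=|z'|$ and
\[
f=\theta(z'')\log r^2+r .
\]
For $r>0$, the complex Hessian of $f$ is block diagonal. On the complex orthogonal complement of $z'$ in $\C^m$, it equals $\lambda I_{m-1}$ with $\lambda=\theta r^{-2}+(2r)^{-1}$. The remaining block $B$ satisfies $|B|=O(1/r)$ and $\operatorname{tr}B=(4r)^{-1}+O(|\log r|)$. Hence, as $r\to0$,
\[
\sigma_j(dd^cf)=\Bigl(\tbinom{m-1}{j}+o(1)\Bigr)\lambda^j\quad(j<m),\qquad
\sigma_m(dd^cf)=\lambda^{m-1}\Bigl(\frac1{4r}+O(|\log r|)\Bigr).
\]
So $dd^cf\in\Gamma_m$ for small $r>0$. Since $f=-\infty$ on $Y$, it is $(0,m)$-subharmonic near $Y$. Multiplying $f$ by a cutoff function equal to $1$ near $Y$ gives a quasi-$m$-subharmonic function $u$. Its Lelong number is $2\theta$ on $Y$ and zero elsewhere.

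(2) Let $G$ be the product of $-|z|^{2-2n/m}$ and a cutoff function equal to $1$ near $0$. Then $u=\sum_j2^{-j}G(z-x_j)$ has the required property for any dense sequence $(x_j)$.
\end{proof}

\begin{remark}
Theorem \ref{thm:local} is local, but our proof of Theorem \ref{thm:main} uses compactness and the K\"ahler condition, most importantly through the mass identity \eqref{eq:mass}. On a domain in $\C^n$, the Chern--Levine--Nirenberg inequality bounds the corresponding masses only by a power of $t$, which is not enough for our argument. We therefore leave open whether Theorem \ref{thm:main} holds locally, and whether it holds for the Hermitian backgrounds of \cite{KN26,Sun26}.
\end{remark}

\end{document}
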